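\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm} \parskip1pt
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb R} \def\Z{\mathbb Z} \def\Q{\mathbb Q} \def\C{\mathbb C}
\def\fn{\mathfrak n} \def\fd{\mathfrak d} \def\fs{\mathfrak s}
\def\ft{\mathfrak t} \def\fa{\mathfrak a} \def\fh{\mathfrak h}
\def\fz{\mathfrak z} \def\fj{\mathfrak j}
\def\bG{{\bf G}} \def\bS{{\bf S}} \def\bT{{\bf T}} \def\bH{{\bf H}}
\def\bL{{\bf L}} \def\bA{{\bf A}}
\def\Aut{{\rm Aut}\,} \def\Gal{{\rm Gal}\,} \def\tr{{\rm tr}}
\def\pf{\noindent{\it Proof}: }

\begin{document}
\title{The nilmanifolds admitting Anosov diffeomorphisms, and the inverse
Galois problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

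Let $M$ be a compact nilmanifold or, more generally, an infra-nilmanifold.
When does $M$ carry an Anosov diffeomorphism? The question goes back to
Smale~\cite{Sm}, and it has remained open even for nilmanifolds; see~\cite{Sp}.
By the work of Franks and Manning it amounts to asking for a hyperbolic matrix
in $GL(n,\Z)$ satisfying a given system of quadratic equations. Answers are
known for particular classes, among them flat manifolds~\cite{Po}, manifolds
modelled on free nilpotent groups \cite{D1}, \cite{DeD}, nilmanifolds of
dimension at most~8 \cite{LW}, and nilmanifolds associated with graphs
\cite{DM}, \cite{DW}. In this paper we give an effective answer for all
infra-nilmanifolds.

Two reasons why the answer can be negative are pointed out by Dani
in~\cite{D2}. One is the presence of a one-dimensional commutator subgroup. The
other occurs in his example of a 2-step group, whose automorphisms act on the
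abelianization through scalars and the 5-dimensional irreducible representation
of $PSL(2,\R)$. In both cases there is a piece of the Lie algebra on which the
automorphisms of a lattice have to preserve volume, and on which no volume
preserving automorphism is hyperbolic. We show that, suitably formulated, this
is the only obstruction.

Let $\fn$ be the rational Lie algebra of $M$, and $\fd$ the algebra of its
derivations commuting with the holonomy group. Call a composition factor $U$ of
the $\fd\otimes\R$-module $\fn\otimes\R$ {\it neutral} if no element of
$\fd\otimes\R$ acts on $U$ with trace zero and without eigenvalues on the
imaginary axis. We prove that {\it $M$ admits an Anosov diffeomorphism if and
only if on every neutral factor some element of $\fd$ has irrational trace};
see Theorem~\ref{main}. We deduce that {\it the existence of an Anosov
diffeomorphism can be decided in deterministic polynomial time} from the
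structure constants and the holonomy; see Theorem~\ref{alg}. The nilmanifolds
with ergodic automorphisms are characterized in Theorem~\ref{erg}.

The problem is also often posed for Lie groups: which simply connected
nilpotent Lie groups $N$ contain {\it some} lattice with an Anosov quotient?
Here the outcome is quite different. Our criterion gives a necessary condition
on $N$ which does not refer to any lattice. We show that {\it this condition is
sufficient, for all $N$ having a lattice, if and only if every finite split
embedding problem over $\Q$ is solvable}; see Corollary~\ref{equiv}. The latter
statement is a well-known open strengthening of the inverse Galois problem. In
particular, for each finite group $\Phi$ of order at least 7 we construct a
3-step group $N$ which has an Anosov quotient exactly when $\Phi$ is the Galois
group of a totally real number field; see Theorem~\ref{galois}.

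The idea of obtaining Anosov automorphisms from arithmetic groups goes back to
\cite{AS} and~\cite{D1}, where sufficient conditions are given. Galois actions
on rational forms were used for this purpose in \cite{De} and, for the Lie
algebras of graphs, in~\cite{DW}; the latter paper is the closest precedent for
$\S\S\,$\ref{groups} and~\ref{3step}. Our main tools are the theorem of Borel
and Harish-Chandra, Selberg's recurrence argument, Cayley transforms, and a
device of Serre for controlling complex conjugation in Galois groups.

\section{Lie algebras and arithmetic groups}\label{prelim}

For a vector space $V$ over $\Q$ we write $V_\R$ and $V_\C$ for its extensions
of scalars. Eigenvalues and composition factors are always counted with
multiplicity. An invertible linear map is {\it hyperbolic} if it has no
eigenvalue of modulus~1. By a power of an element we mean a positive power.

Let $N$ be a simply connected nilpotent Lie group. If $\Lambda$ is a lattice in
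$N$ then the $\Q$-span $\fn$ of $\log\Lambda$ is a rational form of the Lie
algebra of $N$, and every rational form arises in this way. We identify
$\Aut(N)$ with $\Aut(\fn_\R)$ and fix a basis of $\fn$. The stabilizer of
$\Lambda$ in $\Aut(N)$ is commensurable with $\Aut(\fn)\cap GL(n,\Z)$; see
\cite{R}, Chapter~II and \cite{Se}, Chapter~6.

An infra-nilmanifold is a quotient $M=\Gamma\backslash N$, where $\Gamma$ is a
torsion-free discrete cocompact subgroup of $N\rtimes F$ projecting onto a
finite group $F$ of automorphisms, the holonomy group. Let $\fn$ be the
rational form given by the lattice $\Gamma\cap N$. Up to an affine
diffeomorphism we may, and shall, assume that $F\subset\Aut(\fn)$ and
$\Gamma\subset(\exp\fn)\rtimes F$; see~\cite{DV}. An {\it automorphism of $M$}
is an element of $\Aut(N)$ normalizing $\Gamma$. It induces a diffeomorphism of
$M$, which is Anosov if the automorphism is hyperbolic. In the other direction
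we have the following consequence of Manning's theorem~\cite{M}; see \cite{DV}
and \cite{DeD}.

\begin{theorem}\label{FM}
If $M$ admits an Anosov diffeomorphism then $\fn$ has a hyperbolic automorphism
which commutes with $F$, and whose characteristic polynomial has integer
coefficients and constant term $\pm1$.
\end{theorem}

Let $\bG$ be the identity component of the centralizer of $F$ in
$\Aut(\fn_\C)$. It is an algebraic group defined over $\Q$. Its Lie algebra
over $\Q$ is the algebra $\fd$ of derivations of $\fn$ commuting with $F$.

\begin{lemma}\label{power}
Every automorphism of $M$ has a power in $\bG(\Z)$, and every element of
$\bG(\Z)$ has a power which is an automorphism of $M$. The manifold $M$ admits
an Anosov diffeomorphism if and only if $\bG(\Z)$ contains a hyperbolic
element.
\end{lemma}

\pf An automorphism of $M$ preserves $\Gamma\cap N$ and normalizes $F$, which
gives the first assertion. Let $\Lambda'$ be the group generated by the
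$F$-translates of the $N$-components of a finite set of generators of $\Gamma$.
It is a lattice contained in $\exp\fn$, and $\Gamma$ has finite index in
$\Lambda'\rtimes F$. An element of $\bG(\Z)$ has a power preserving $\Lambda'$,
and so normalizing $\Lambda'\rtimes F$. This group has only finitely many
subgroups of each index, so a further power normalizes $\Gamma$. Finally, an
automorphism as in Theorem~\ref{FM} preserves a full $\Z$-lattice in $\fn$, and
hence has a power in $\bG(\Z)$. This proves the lemma.

\medskip
Fix a Levi decomposition $\bG=\bG_u\rtimes(\bS\bT)$ over $\Q$. Here $\bG_u$ is
the unipotent radical, $\bS$ is semisimple, and $\bT$ is a torus commuting with
$\bS$. Let $\bT_0$ be the largest $\Q$-anisotropic subtorus of $\bT$, and let
$\fs$, $\ft$, $\ft_0$ be the respective Lie algebras over $\Q$.

Let $X$ be the group of differentials of the algebraic characters of $\bG$. It
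is a finitely generated group of linear forms on $\fd_\C$, all defined over one
number field. A character is defined over $\Q$ if and only if its differential
is {\it rational}, by which we mean that it takes rational values on $\fd$.
Restriction identifies $X$ with a subgroup of finite index in the character
group of $\bT$, compatibly with the Galois action. Hence an element of $X$ is
rational if and only if it vanishes on $\ft_0$.

Now let $U$ be a composition factor of the $\fd_\R$-module $\fn_\R$. It is also
a module for $\bG(\R)$, on which $\bG_u(\R)$ acts trivially. The determinant
$\det_U$ is a character of $\bG$, so its differential $\tr_U$ belongs to $X$.
We note two facts.
\begin{itemize}
\item[(A)] If $\tr_U$ is rational then $\det_U=\pm1$ on $\bG(\Z)$. Indeed the
values are rational numbers and, being products of eigenvalues, algebraic
units.
\item[(B)] An endomorphism of $U$ commuting with $\fd_\R$ has only one
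eigenvalue up to complex conjugation, by irreducibility. In particular, for
$T\in\ft_\R$ all eigenvalues of $T$ on $U$ have real part $\tr_U(T)/\dim U$.
\end{itemize}
Let $z(U)$ be the least number of eigenvalues on $U$ with real part zero, among
all $D\in\fd_\R$ with $\tr_U(D)=0$. Thus $U$ is neutral when $z(U)>0$. Let
$\fa$ be a maximal $\R$-diagonalizable subalgebra of $\fs_\R$, and let $U^\fa$
be the subspace of $U$ annihilated by it.

\begin{lemma}\label{z}
We have $z(U)=\dim U^\fa$. The factor $U$ is neutral if and only if the weights
of $\fa$ on $U$ lie in the lattice generated by the restricted roots of
$\fs_\R$.
\end{lemma}

\pf Any $D\in\fd_\R$ acts on $U$ as $S+T$, with $S\in\fs_\R$ and $T\in\ft_\R$.
If $\tr_U(D)=0$ then $\tr_U(T)=0$. By (B) the real parts of the eigenvalues of
$D$ are then the eigenvalues of the $\R$-diagonalizable component of $S$ in its
real Jordan decomposition. This component is conjugate to an element of $\fa$,
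so $z(U)\geq\dim U^\fa$. A generic element of $\fa$ gives equality.

The second assertion is standard; we recall the argument. By irreducibility the
weights lie in one coset of the root lattice. Suppose that this is the lattice
itself, and that a shortest weight $\lambda$ is nonzero. Write $\lambda$ as a
sum of roots $\alpha_1+\dots+\alpha_m$ with $m$ minimal. Then
$(\alpha_i,\alpha_j)\geq0$ for all $i,j$, and so
$(\lambda,\alpha_1)\geq|\alpha_1|^2$. By the representation theory of
$\mathfrak{sl}_2$, $\lambda-\alpha_1$ is a weight. It is shorter than
$\lambda$, a contradiction. This proves the lemma.

\section{Anosov diffeomorphisms}\label{anosov}

We first show how to pass from a real derivation to an integral automorphism.
The recurrence argument is the one in Selberg's lemma; see \cite{R}, Chapter~V.

\begin{proposition}\label{rec}
Let $\bH\subset GL(n,\C)$ be a connected algebraic group defined over $\Q$. Let
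$D$ be an $\R$-diagonalizable element of the Lie algebra of $\bH(\R)$,
annihilated by the differentials of all $\Q$-characters of $\bH$. Suppose that
$D$ has $p$ positive and $q$ negative eigenvalues. Then some element of
$\bH(\Z)$ has at least $p$ eigenvalues of modulus $>1$ and at least $q$ of
modulus $<1$.
\end{proposition}

\pf Let $\bL$ be the identity component of the common kernel of the
$\Q$-characters of $\bH$. It is generated by a unipotent group, a semisimple
group and a $\Q$-anisotropic torus, so it has no nontrivial $\Q$-character. By
the theorem of Borel and Harish-Chandra~\cite{BH}, $\bL(\R)/\bL(\Z)$ has a
finite invariant measure. Put $a=\exp D\in\bL(\R)$, and let $\Omega$ be a small
relatively compact neighbourhood of the identity in $\bL(\R)$. By Poincar\'e
recurrence there are arbitrarily large $m$ for which $\Omega^{-1}a^m\Omega$
contains an element $\gamma$ of $\bL(\Z)$. Then $\gamma$ is conjugate to $a^mu$
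and $\gamma^{-1}$ to $a^{-m}u^{-1}$, for some $u\in\Omega\Omega^{-1}$.

Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\gamma$, in order of decreasing
modulus. Suppose $p\geq1$. Let $s$ be the sum of the positive eigenvalues of
$D$, and $\varepsilon$ the least of them. Then $e^s$ is a simple eigenvalue of
$\wedge^pa$, larger than all the others. If $\Omega$ is small enough, the
corresponding diagonal entry of $\wedge^pu$, in an eigenbasis for $\wedge^pa$,
is at least $1/2$. Hence for large $m$
$$\binom np|\mu_1\cdots\mu_p|\ \geq\ |\tr\wedge^p(a^mu)|\ \geq\ e^{ms}/4.$$
On the other hand
$$|\mu_1\cdots\mu_{p-1}|\ \leq\ \|\wedge^{p-1}(a^mu)\|\ \leq\
Ce^{m(s-\varepsilon)},$$
with $C$ independent of $m$. Therefore $|\mu_p|>1$ for large $m$. The same
argument applies to $\gamma^{-1}$ and $-D$. This proves the proposition.

\medskip
Let $\nu(M)$ be the least number of eigenvalues of modulus 1 of an automorphism
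of $M$, namely the least possible dimension of its center bundle.

\begin{theorem}\label{main}
For every infra-nilmanifold $M$,
$$\nu(M)=\sum_{\tr_U\ {\rm rational}}z(U),$$
the sum being over the composition factors $U$ of the $\fd_\R$-module $\fn_\R$
with rational trace. The manifold $M$ admits an Anosov diffeomorphism if and
only if no neutral factor has rational trace.
\end{theorem}

\pf Denote the sum by $r$. By Lemma~\ref{power} we may compute $\nu(M)$ using
the elements of $\bG(\Z)$, and the second assertion follows from the first.

Let $\gamma\in\bG(\Z)$. The positive diagonalizable component in the real
Jordan decomposition of $\gamma$ has the form $\exp D$ with $D\in\fd_\R$. On
each factor $U$ the eigenvalues of $D$ are the logarithms of the moduli of
those of $\gamma$. If $\tr_U$ is rational then $\tr_U(D)=0$ by (A), so $\gamma$
has at least $z(U)$ eigenvalues of modulus 1 on $U$. Thus $\nu(M)\geq r$.

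For the converse choose $S\in\fa$ whose kernel on each $U$ is $U^\fa$. The
forms $\tr_U$ which are not rational are all nonzero on $\ft_0$, so there is
$T\in(\ft_0)_\R$ at which none of them vanishes. Replacing $T$ by its
$\R$-diagonalizable component, which lies in $(\ft_0)_\R$ and has the same
traces, we may assume that $T$ is $\R$-diagonalizable. By (B), $T$ acts on each
$U$ as a scalar, and the scalar is zero precisely when $\tr_U$ is rational.

Put $D=S+kT$ with $k$ large. It is $\R$-diagonalizable, and is annihilated by
the rational elements of $X$. Its kernel on $U$ is $U^\fa$ if $\tr_U$ is
rational, and is zero otherwise. By Lemma~\ref{z} the eigenvalue $0$ of $D$ has
multiplicity $r$. Proposition~\ref{rec} now gives an element of $\bG(\Z)$ with
at most $r$ eigenvalues of modulus~1. This proves the theorem.

\begin{remark}{\rm
In the 2-step example of \cite{D2} the abelianization is an irreducible module
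defined over $\Q$, so its trace is rational. Its weights are $4,2,0,-2,-4$, so
it is neutral. Next consider the product of two Heisenberg groups of
dimension~3. The factors are two planes, which are not neutral, and two lines,
which are. The traces on the lines are rational for a product lattice. They are
not rational when $\fn$ is the Heisenberg algebra over a real quadratic field,
and this gives the example in~\cite{Sm}.}
\end{remark}

\begin{remark}{\rm
For a flat manifold $\fd$ is the commutant of $F$, a product of simple
associative $\Q$-algebras $A_i$. The factors $U$ correspond to the simple
components of the algebras $A_i\otimes\R$. A factor is neutral exactly when the
component is a division algebra. Its trace is rational exactly when the
component is the whole of $A_i\otimes\R$. Thus there is an Anosov
diffeomorphism unless some rational isotypic component of the holonomy
representation is irreducible over $\R$. This is the theorem of
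Porteous~\cite{Po}.}
\end{remark}

\section{An algorithm}\label{algorithm}

The criterion involves the real structure of $\fs$, and a field splitting $\fs$
and $\ft$ may have very large degree. We show that it is enough to handle a
bounded number of eigenvalues at a time.

\begin{theorem}\label{alg}
There is a deterministic polynomial time algorithm which, given the structure
constants of $\fn$ and matrices generating $F$, written in binary, computes
$\nu(M)$. In particular it decides whether $M$ admits an Anosov diffeomorphism.
\end{theorem}

\pf We use the standard polynomial time algorithms for linear algebra over a
number field, for factoring rational polynomials, and for exact arithmetic and
sign tests in a subfield of $\C$ generated by a bounded number of given
algebraic numbers; see for instance~\cite{Lo}.

{\it Step 1}. Compute $\fd$, which is defined by linear equations. Compute its
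radical $\mathfrak r$, which is the orthogonal complement of $[\fd,\fd]$ for
the Killing form. The ideal $\fj=[\fd,\mathfrak r]$ acts nilpotently on $\fn$.
Form the module $V=\bigoplus_i\fj^i\fn/\fj^{i+1}\fn$. A basis of $\fj^i\fn$ can
be selected inductively among products of $i$ basis matrices of $\fj$ applied
to basis vectors of $\fn$, so all numbers have polynomial length. The modules
$V_\R$ and $\fn_\R$ have the same composition factors. The image of $\fd$ in
$\mathfrak{gl}(V)$ is the direct sum of its center $\fz$ and its derived
algebra, which we identify with $\fs$. Compute a Cartan subalgebra $\fh$ of
$\fs$ over $\Q$; this takes deterministic polynomial time by~\cite{GIR}.

{\it Step 2}. List the weights of $\fh\oplus\fz$ on $V_\C$ with their
multiplicities, as follows. Let $H_1,\dots,H_d$ be a basis of $\fh\oplus\fz$.
The element $H=\sum k^iH_i$ separates the weights for all but at most
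$d(\dim V)^2$ integers $k$. We find such a $k$ by maximizing the number of
distinct eigenvalues of $H$ over $0\leq k\leq d(\dim V)^2$. The weights
$\lambda$ then correspond to the eigenvalues $\theta$ of $H$. The generalized
weight space and the values $\lambda(H_i)$ are obtained by linear algebra over
$\Q(\theta)$. In the same way list the roots $\alpha$ of $\fh$ in $\fs_\C$,
with root vectors $E_\alpha$ and coroots $H_\alpha$. A bar will denote complex
conjugation.

{\it Step 3}. Let $R$ be the set of imaginary roots, those with
$\bar\alpha=-\alpha$. Mark $\alpha\in R$ if it is noncompact, that is, if the
Killing form is positive on the pair $E_\alpha,\overline{E_\alpha}$. As long as
$R$ contains a marked root, choose one such root $\alpha$ and record it.
Replace $R$ by $\{\beta\in R\mid\beta(H_\alpha)=0\}$, and reverse the marking
of each remaining $\beta$ for which $\alpha+\beta$ is a root. Let
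$\alpha_1,\dots,\alpha_l$ be the recorded roots. They are orthogonal, so
$l\leq\dim\fh$.

{\it Step 4}. Output the sum of the multiplicities of the weights $\lambda$
such that
$$(\lambda+\bar\lambda)(\fz)\subset\Q,\qquad
(\lambda+\bar\lambda)(\fh)=0,\qquad
\lambda(H_{\alpha_1})=\dots=\lambda(H_{\alpha_l})=0.\eqno(1)$$

There are polynomially many tests in Steps 3 and 4. Each involves the data from
Step~2 for at most three weights or roots. Hence the running time is
polynomial.

We now show that the output is $\nu(M)$. Choose a Cartan involution of $\fs_\R$
preserving $\fh_\R$, and let $\fh_1$ be the $\R$-diagonalizable part of
$\fh_\R$. We recall the following from \cite{K}, $\S\,$VI.7. The Cayley
transform $\kappa_\alpha$ of a noncompact imaginary root $\alpha$ is an inner
automorphism of $\fs_\C$. It carries $\fh_\C$ to the complexification of a real
Cartan subalgebra with $\R$-diagonalizable part
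$\kappa_\alpha(\fh_1\oplus\R H_\alpha)$. The imaginary roots of the new
subalgebra are the transforms of the imaginary roots $\beta$ orthogonal to
$\alpha$. The type of $\beta$, compact or noncompact, changes exactly when
$\alpha+\beta$ is a root (Proposition~6.72 there). A Cartan subalgebra without
noncompact imaginary roots is maximally noncompact (Proposition~6.70).

Thus Step~3 follows a sequence of Cayley transforms which ends at a maximally
noncompact Cartan subalgebra. Consequently
$\fh_1\oplus\bigoplus_j\R H_{\alpha_j}$ is conjugate to $\fa$ under an inner
automorphism of $\fs_\C$. A weight vanishes on this space if and only if it
satisfies the last two conditions in (1). By Lemma~\ref{z}, the weights of
$U_\C$ satisfying these two conditions have total multiplicity $z(U)$.

Finally $\tr_U$ vanishes on $\fs$, and by (B) every weight $\lambda$ of $U_\C$
satisfies $\lambda+\bar\lambda=2\,\tr_U/\dim U$ on $\fz$. So the first
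condition in (1) holds if and only if $\tr_U$ is rational. The assertion now
follows from Theorem~\ref{main}.

\section{Ergodic automorphisms}\label{ergodic}

In this section $M$ is a nilmanifold and $V=\fn/[\fn,\fn]$. An automorphism of
$M$ is ergodic if and only if none of its eigenvalues on $V$ is a root of
unity; see~\cite{Pa}. Let $\bS_1$ be the product of those $\Q$-simple factors
of $\bS$ whose groups of real points are noncompact, and let $\fs_1$ be its Lie
algebra. The nilmanifolds in the 2-step example of \cite{D2} have no ergodic
automorphisms. The following describes all nilmanifolds with this property.

\begin{theorem}\label{erg}
The nilmanifold $M$ has no ergodic automorphism if and only if the $\fd$-module
$V$ has a composition factor $W$, over $\Q$, such that

i) every composition factor of $W_\R$ has rational trace, and

ii) every element of $\fs_1$ is singular on $W$.
\end{theorem}

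\pf An element of $\bG$ has the same eigenvalues on $V$ as its projection to
$\bS\bT$. The projection of $\bG(\Z)$ is an arithmetic group, commensurable
with $\bS_1(\Z)\bT(\Z)$, and $\bS_1(\Z)$ is Zariski dense in $\bS_1$;
see~\cite{B}. Hence the identity component of its Zariski closure is
$\bA=\bS_1\bT_1$, where $\bT_1$ is the identity component of the Zariski
closure of $\bT(\Z)$.

Choose $m\geq1$ divisible by the orders of all roots of unity of degree at most
$\dim V$. Powers of ergodic automorphisms are ergodic. So an ergodic
automorphism exists if and only if $\det_V(g^m-1)$ does not vanish identically
on $\bA$. This holds if and only if $0$ is not a weight of a maximal torus of
$\bA$ on $V_\C$.

Let $W$ be a composition factor of $V$. The fixed space of $\bT_1$ in $W$ is a
submodule, so it is $0$ or $W$. Thus $0$ is a weight of $\bA$ on $W_\C$ if and
only if $\bT_1$ acts trivially and $0$ is a weight of $\bS_1$. The latter
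condition is (ii). It remains to see that the former is (i).

By Kronecker's theorem, $\bT_1$ acts trivially if and only if all eigenvalues
of all elements of $\bT(\Z)$ on $W$ have modulus~1. By (B) this means that
$|\det_U|=1$ on $\bT(\Z)$ for each factor $U$ of $W_\R$. If $\tr_U$ is rational
this holds by (A). Conversely, if it holds then $|\det_U|=1$ on $\bT_0(\R)$,
since $\bT_0(\Z)$ is a lattice in that group. Then $\tr_U$ vanishes on $\ft_0$
and so is rational. This proves the theorem.

\section{Lie groups with Anosov lattices}\label{groups}

We now fix a simply connected nilpotent Lie group $N$ having a lattice, and
allow the lattice to vary. Call a lattice $\Lambda$ {\it Anosov} if
$\Lambda\backslash N$ admits an Anosov diffeomorphism. From now on $F$ is
trivial. The algebras $\fn_\R$ and $\fd_\R$, the group $X$, and the neutral
factors with their traces depend only on $N$. By Theorem~\ref{main}, the
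lattice matters only in determining which elements of $X$ are rational.

Let $\cal S$ be the group of semilinear automorphisms of $\fn_\C$. These are
the bijections $s$ which preserve sums and brackets and satisfy
$s(tv)=\sigma_s(t)s(v)$, $t\in\C$, for some field automorphism $\sigma_s$ of
$\C$. A rational form gives an embedding of $\Aut(\C)$ in $\cal S$, for which
${\cal S}=\Aut(\fn_\C)\rtimes\Aut(\C)$. The group $\cal S$ acts on $X$ by
$$(s\xi)(D)=\sigma_s\bigl(\xi(s^{-1}Ds)\bigr).$$
The subgroup $\bG$ acts trivially, and $\xi$ is rational if and only if it is
fixed by the embedded copy of $\Aut(\C)$. Consider the following condition on
$N$.
$$\hbox{\it No neutral factor of $\fn_\R$ has its trace fixed by $\cal S$.}
\eqno(*)$$
Theorem~\ref{main} immediately yields the following.

\begin{corollary}\label{nec}
If $N$ has an Anosov lattice then $(*)$ holds. If $(*)$ holds and
$\Aut(\fn_\C)$ is connected then every lattice in $N$ is Anosov.
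\end{corollary}

In general one has to find a rational form whose Galois group acts on $X$ in
the same way as $\cal S$. A {\it split embedding problem} over $\Q$ consists of
a finite Galois extension $K\subset\C$ of $\Q$, with group $\Sigma$, and a
finite group $\Pi=\Phi\rtimes\Sigma$. A {\it solution} is a continuous
surjective homomorphism $\psi:\Gal(\overline\Q/\Q)\to\Pi$ whose composite with
$\Pi\to\Sigma$ is restriction to $K$. Let $\iota$ denote complex conjugation
and put $c=\iota|_K\in\Sigma\subset\Pi$. We call the solution {\it real} if
$\psi(\iota)=c$.

It is conjectured that every split embedding problem has a solution;
see~\cite{DD}. The case $K=\Q$ is the inverse Galois problem. In that case the
next lemma is an observation of Serre (see~\cite{KM}), which we adapt.

\begin{lemma}\label{serre}
If every split embedding problem over $\Q$ has a solution, then every such
problem has a real solution.
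\end{lemma}

\pf Let $t\in\Pi$ be an involution which is not conjugate to an element of
$\Sigma$, and let $B_t={\mathbb F}_2[\Pi/\langle t\rangle]$. By Shapiro's lemma
there is a class in $H^2(\Pi,B_t)\cong H^2(\langle t\rangle,{\mathbb F}_2)$
whose restriction to $\langle t\rangle$ is nonzero. Its restriction to $\Sigma$
is zero, because $\Sigma$ acts freely on $\Pi/\langle t\rangle$. Taken
together, these classes define an extension $\tilde\Pi$ of $\Pi$ by
$\bigoplus_tB_t$. It splits over $\Sigma$, and no $t$ as above lifts to an
involution in $\tilde\Pi$.

Thus $\tilde\Pi\to\Sigma$ is a split embedding problem. Let $\psi$ be the
projection to $\Pi$ of a solution. Then $\psi(\iota)$ lifts to an element of
order at most 2, so it is conjugate to an element of $\Sigma$. As
$\Pi=\Phi\Sigma$, the conjugating element can be taken in $\Phi$. Conjugating
$\psi$ by it we get a real solution. This proves the lemma.

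\begin{theorem}\label{suff}
Suppose that every split embedding problem over $\Q$ has a solution. Then every
$N$ which has a lattice and satisfies $(*)$ has an Anosov lattice.
\end{theorem}

\pf Fix a rational form $\fn$. An algebraic group over a field has a finite
subgroup, defined over that field, which meets every connected component; this
goes back to Borel and Serre, see \cite{Br}, Theorem~1.1. So there is a finite
Galois-stable group $\Phi$ of automorphisms of $\fn\otimes\overline\Q$ with
$\Aut(\fn_\C)=\bG\Phi$. Let $K$ be a finite Galois extension over which all
elements of $\Phi$ and of $X$ are defined, and let $\Sigma$ be its group. Then
$\Pi=\Phi\rtimes\Sigma$ acts on $X$, with the same image as $\cal S$.

By Lemma~\ref{serre} there is a real solution
$\psi(\sigma)=(\varphi_\sigma,\sigma|_K)$. The maps
$\varphi_\sigma\circ\sigma$ define a continuous semilinear action of
$\Gal(\overline\Q/\Q)$ on $\fn\otimes\overline\Q$. By Galois descent its fixed
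points form a rational form $\fn'$. Since $\varphi_\iota=1$, it is contained in
$\fn_\R$. For this form the Galois group acts on $X$ through the whole of
$\Pi$. By $(*)$ no neutral factor has rational trace with respect to $\fn'$,
and Theorem~\ref{main} completes the proof.

\medskip
No conjecture is needed if one is willing to double the group. The following
extends a result of Lauret~\cite{L} on positively graded rational Lie algebras.

\begin{corollary}\label{double}
If $N$ has a lattice and a hyperbolic automorphism, then $N\times N$ has an
Anosov lattice.
\end{corollary}

\pf The logarithm $D$ of the positive diagonalizable component of the
automorphism is an invertible $\R$-diagonalizable derivation. Let $\fn$ and $K$
be as in the preceding proof, and let $k$ be a real quadratic field not
contained in $K$. Then $\fn\otimes k$ is a rational form of
$\fn_\R\oplus\fn_\R$. The group $\bH$ obtained from $\bG$ by restriction of
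scalars from $k$ to $\Q$ acts on it, and $\bH=\bG\times\bG$ over $\R$. A field
automorphism which is trivial on $K$ but not on $k$ interchanges the two
components of a character $(\chi_1,\chi_2)$ of $\bH$. So every $\Q$-character
has $\chi_1=\chi_2$, and Proposition~\ref{rec} applies to $(D,-D)$. This proves
the corollary.

\section{A family of 3-step nilpotent Lie groups}\label{3step}

We now show that the hypothesis in Theorem~\ref{suff} cannot be avoided. As
in~\cite{D2}, we use brackets of length three to cut down the automorphism
group.

\begin{theorem}\label{galois}
Given a split embedding problem over $\Q$ with $|\Pi|\geq7$, there is a simply
connected 3-step nilpotent Lie group $N$ with the following properties. It has
a lattice and satisfies $(*)$, and it has an Anosov lattice if and only if the
problem has a real solution.

In particular, for every finite group $\Phi$ of order at least $7$ there is
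such a group $N$ which has an Anosov lattice if and only if $\Phi$ is the
Galois group of a totally real Galois extension of $\Q$.
\end{theorem}

\pf Write $\bar g$ for the image in $\Sigma$ of $g\in\Pi$. Let $Y$ be the
disjoint union of the coset spaces $\Pi/\Delta$, where $\Delta$ runs over the
proper subgroups of $\Pi$ containing $c$. Let $E$ be the disjoint union of $Y$
and two free $\Pi$-orbits $\{a_g\}$ and $\{b_g\}$, with $ha_g=a_{hg}$ and
$hb_g=b_{hg}$. Put $E'=E\setminus\{a_1,b_1\}$.

Choose $t_x\in K\setminus\{0,1\}$, for $x\in E'$, such that the numbers
$f(\sigma(t_x))$ are pairwise distinct as $x$ runs over $E'$, $\sigma$ over
$\Sigma$, and $f$ over the six functions
$$t,\quad 1/t,\quad 1-t,\quad 1/(1-t),\quad t/(t-1),\quad (t-1)/t.\eqno(2)$$
This is possible since the map $t\mapsto(\sigma(t))_\sigma$ from $K$ to
$\C^\Sigma$ has Zariski dense image. In particular $t_x\neq-1$. Let $\fn_\C$ be
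the quotient of the free 3-step nilpotent complex Lie algebra on $E$ by the
relations
\begin{gather*}
[x,[x,x']]=0\quad(x,x'\in E),\qquad [y,y']=0\quad(y,y'\in Y),\\
[a_g,[b_g,gx]]=\bar g(t_x)\,[b_g,[a_g,gx]]\quad(g\in\Pi,\ x\in E').
\end{gather*}
This algebra is graded by $\Z^E$. Consider the component spanned by the
brackets of three distinct generators. It is zero if all three lie in $Y$. For
a triple $\{y,y',w\}$ with $y,y'\in Y$ and $w\notin Y$ it is one-dimensional,
spanned by $[y,[y',w]]=[y',[y,w]]$. It is also one-dimensional for a triple
$\{a_g,b_g,gx\}$; such a triple determines $g$ and $x$. For all other triples
it is two-dimensional.

If $g\in\Pi$ and $\sigma\in\Aut(\C)$ satisfy $\sigma|_K=\bar g$, then the
$\sigma$-semilinear map permuting the generators by $g$ preserves the
relations. It defines an element $s_{g,\sigma}$ of $\cal S$. The relations are
defined over $K$, so by Galois descent the maps $s_{g,\sigma}$ with
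$g=\sigma|_K\in\Sigma$ define a rational form $\fn$. Let $N$ be the simply
connected group with Lie algebra $\fn_\R$. It has a lattice, and complex
conjugation with respect to $\fn_\R$ is $s_{c,\iota}$.

We first determine the action of $\cal S$ on the abelianization. Let $x,x'\in E$
be distinct, and take $w=a_h$ with $a_h,b_h\notin\{x,x'\}$. The description
above, together with $t_x\neq -1$, shows that
$$[x,[x',w]]+[x',[x,w]]\neq0.$$
If $v\equiv\sum v_xx$ modulo commutators, then $v_xv_{x'}$ times this vector is
a homogeneous component of $[v,[v,w]]$. Using also the first set of relations
we see that $({\rm ad}\,v)^2=0$ if and only if at most one $v_x$ is nonzero.
Hence each $s\in\cal S$ permutes the coordinate axes of the abelianization. Let
$\pi(s)$ be the resulting permutation of $E$.

Say that an ordered triple $(x,x',w)$ of distinct generators has {\it modulus}
$t$ if $[x,[x',w]]=t\,[x',[x,w]]\neq0$. Brackets of length three depend only on
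the classes of their entries modulo commutators. So $\pi(s)$ takes a triple of
modulus $t$ to one of modulus $\sigma_s(t)$. By the Jacobi identity the six
orderings of $\{a_g,b_g,gx\}$ have the moduli $f(\bar g(t_x))$, with $f$ as
in~(2). The only other modulus which occurs is~1. By the choice of the $t_x$ it
follows that $\pi(s)$ takes $(a_1,b_1,x)$ to $(a_g,b_g,gx)$, for some $g$ with
$\bar g=\sigma_s|_K$. The element $g$ is determined by the image of $a_1$, so
it does not depend on $x$. Thus $\pi$ is a homomorphism of $\cal S$ onto $\Pi$,
and
$$\overline{\pi(s)}=\sigma_s|_K\quad\hbox{for all }s\in{\cal S}.\eqno(3)$$

In particular $\bG$ acts diagonally on the abelianization. Let $e_x\in X$, for
$x\in E$, be the diagonal entries of the action of $\fd_\C$. They are linearly
independent because of the grading, and $se_x=e_{\pi(s)x}$. Considering the
lower central series we see that the composition factors of $\fn_\C$ are
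one-dimensional. Their weights $\lambda$ are the $e_x$, and sums of two or
three of the $e_x$ with distinct indices not all in $Y$. The algebra $\fd$ is
therefore solvable, so every factor of $\fn_\R$ is neutral. The traces of these
factors are positive multiples of the forms $\lambda+c\lambda$.

We claim that no form $\lambda+c\lambda$ is fixed by $\Pi$. It involves at most
six of the $e_x$, with positive coefficients. If one of the indices lies
outside $Y$ then the orbit of that index has $|\Pi|\geq7$ elements, and the
claim follows. Otherwise $\lambda=e_y$ with $y\in Y$, and invariance would mean
that $\{y,cy\}$ is an orbit. But the orbits in $Y$ have at least two elements.
Those with exactly two are fixed pointwise by $c$, since a subgroup of index 2
is normal. This proves the claim, and hence $(*)$.

Now take any lattice in $N$. Composing the corresponding embedding
$\Aut(\C)\to\cal S$ with $\pi$ we get a homomorphism $\psi$ into $\Pi$. It
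factors through the Galois group of a number field, since the $e_x$ belong to
$X$. By (3) it lifts restriction to $K$. Also $\psi(\iota)=c$, since the
rational form lies in $\fn_\R$. Let $\Delta$ be the image of $\psi$. If
$\Delta\neq\Pi$ then $\Delta$ fixes a point $y$ of $\Pi/\Delta\subset Y$. In
that case $e_y$ is the rational trace of a one-dimensional factor, and the
lattice is not Anosov. If $\Delta=\Pi$ then $\psi$ is a real solution, and the
lattice is Anosov by the claim and Theorem~\ref{main}.

Conversely let $\psi$ be a real solution. The maps $s_{\psi(\sigma),\sigma}$
define by descent a rational form, which lies in $\fn_\R$ because
$\psi(\iota)=c$. For a corresponding lattice we have $\Delta=\Pi$, so it is
Anosov. This proves the first assertion. The second is the case $K=\Q$.

\begin{corollary}\label{equiv}
The following statements are equivalent.

i) A simply connected nilpotent Lie group has an Anosov lattice if and only if
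it has a lattice and satisfies $(*)$.

ii) Statement (i) holds for 3-step nilpotent Lie groups.

iii) Every split embedding problem over $\Q$ has a solution.
\end{corollary}

\pf Corollary~\ref{nec} and Theorem~\ref{suff} show that (iii) implies (i), and
(i) includes (ii). Given a split embedding problem, we may replace $\Phi$ by
$\Phi\times\Z/7\Z$ and so assume that $|\Pi|\geq7$. If (ii) holds then the
group in Theorem~\ref{galois} has an Anosov lattice, and the problem has a
solution. This proves the corollary.

\end{document}
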